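\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\h}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}

\title{Hyperbolic Manifolds without Hidden Symmetries in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 4$, we construct closed and cusped orientable hyperbolic $n$-manifolds whose fundamental groups are equal to their own commensurators. The number of such manifolds of volume at most $v$ grows like $v^{cv}$. Closed examples can also be found among the rational points of any anisotropic admissible orthogonal group, for every $n\ge 3$. As corollaries, we obtain commensurability classes that consist entirely of chiral manifolds, and lattices that are equal to their own quasi-isometry groups. We also show that every finite group is the isometry group of a hyperbolic $n$-manifold with no hidden symmetries. The proofs produce labelled tilings of $\h^n$ that the commensurator is forced to preserve.
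\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Two finite volume hyperbolic $n$-orbifolds are \textit{commensurable} if some finite cover of one is isometric to a finite cover of the other. The commensurability class of $M=\h^n/\Gamma$ is governed by the \textit{commensurator}
\[
C(\Gamma)=\{g\in\Isom(\h^n) : \Gamma\cap g\Gamma g^{-1}\text{ has finite index in }\Gamma\}.
\]
This group contains the normalizer $N(\Gamma)$, and $N(\Gamma)/\Gamma$ is the isometry group of $M$. The remaining elements of $C(\Gamma)$ are the \textit{hidden symmetries} of $M$. By a theorem of Margulis \cite{Mar}, the index of $\Gamma$ in $C(\Gamma)$ is finite exactly when $\Gamma$ is non-arithmetic. We consider the question of whether, in every dimension, this index can be $1$ for a manifold. Such a manifold has neither symmetries nor hidden symmetries.

In low dimensions the answer is known. A generic closed surface of genus at least three is an example \cite{Gr}. So is the complement of any asymmetric hyperbolic knot with at most twelve crossings, by the computations of Goodman--Heard--Hodgson \cite{GHH}. In higher dimensions, previous work controls the normalizer. Long--Reid \cite{LR} found hyperbolic manifolds with trivial isometry group in all dimensions, and Belolipetsky--Lubotzky \cite{BL} realized every finite group as an isometry group. Recently, Belolipetsky and Cheetham-West \cite{BC} did the same with arithmetic manifolds. These constructions remove symmetries by passing to finite covers, which leaves the commensurator unchanged. To our knowledge, it was not known that a commensurator can be torsion-free in every dimension.

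Our first theorem shows that it can, and that this happens among the rational points of the groups that define the standard cocompact arithmetic lattices. See Section \ref{sec:background} for the definition of an admissible form. Over a field other than $\Q$, every admissible form is anisotropic.

\begin{thm}
\label{thm:main1}
Let $n\ge 3$, and let $f$ be an anisotropic admissible quadratic form of signature $(n,1)$ over a totally real number field $k$. Then $\SO^+(f,k)$ contains infinitely many pairwise incommensurable torsion-free cocompact lattices $\Gamma$ with $C(\Gamma)=\Gamma$.
\end{thm}

Lattices contained in $\Or^+(f,k)$ are \textit{quasi-arithmetic}. Non-arithmetic ones are known in all dimensions, from the work of Agol \cite{Ag}, Belolipetsky--Thomson \cite{BT}, and Bergeron--Haglund--Wise \cite{BHW}. Those manifolds are doubles, so their commensurators contain reflections.

We prove Theorem \ref{thm:main1} by showing that $C(\Gamma)$ preserves a tiling of $\h^n$, together with labels that leave it very little freedom. Labelled canonical tilings are used to compute commensurators of cusped $3$-manifolds in \cite{GHH} and by Millichap--Worden \cite{MW}. Our tiles are universal covers of pieces of one arithmetic manifold. We glue them so that the lattices attached to adjacent tiles are neighbors, in the sense of Kneser \cite{Kn}, at a prime $\p$. Each wall of a tile is then labelled by an isotropic line modulo $\p$. For randomly chosen labels, a maximum principle shows that no closed totally geodesic hypersurface can cross a wall. This makes the tiling canonical.

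A second construction gives cusped examples, and shows that examples are plentiful.

\begin{thm}
\label{thm:main2}
Let $n\ge 4$. There is a constant $c>0$ such that, for all large $v$, there are at least $v^{cv}$ pairwise incommensurable closed orientable hyperbolic manifolds $\h^n/\Gamma$ of volume at most $v$ with $C(\Gamma)=\Gamma$. The same holds for cusped manifolds.
\end{thm}

This is sharp up to the constant, since Burger--Gelander--Lubotzky--Mozes \cite{BGLM} showed that there are at most $v^{c'v}$ hyperbolic $n$-manifolds of volume at most $v$. Gelander--Levit \cite{GL} obtained the same lower bound for the number of all commensurability classes. Like theirs, the manifolds in Theorem \ref{thm:main2} are hybrids of the kind introduced by Gromov and Piatetski-Shapiro \cite{GPS}. The additional ingredient is a tile with $n+1$ recognizable walls, whose normal vectors form a basis of the underlying lattice.

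Since $C(\Gamma)$ contains every lattice commensurable with $\Gamma$, these theorems constrain entire commensurability classes.

\begin{cor}
\label{cor:main1}
Let $M=\h^n/\Gamma$ be as in Theorem \ref{thm:main1} or Theorem \ref{thm:main2}. Every hyperbolic orbifold commensurable with $M$ is an orientable manifold, and its isometry group acts freely and preserves orientation. If $M$ is closed, then no finite cover of $M$ has a self-map of negative degree.
\end{cor}

Individual chiral hyperbolic manifolds were known in all dimensions $n\ge3$ from \cite{BL}, as Weinberger observed (see \cite{Mu}). Chirality of commensurability classes of $3$-manifolds is studied in \cite{TWW}. We also obtain the following strengthening of the Belolipetsky--Lubotzky theorem.

\begin{cor}
\label{cor:main2}
For every $n\ge 4$ and every finite group $G$, there are closed and cusped hyperbolic $n$-manifolds with isometry group $G$ and no hidden symmetries.
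\end{cor}

Finally, Theorem \ref{thm:main2} combines with the work of Schwartz \cite{Sch} to give a strong form of quasi-isometric rigidity.

\begin{cor}
\label{cor:main3}
For every $n\ge 4$, there is a torsion-free non-uniform lattice $\Gamma<\Isom(\h^n)$ that is equal to its own quasi-isometry group. Every finitely generated torsion-free group quasi-isometric to $\Gamma$ is isomorphic to a finite index subgroup of $\Gamma$.
\end{cor}

The paper is organized as follows. Section \ref{sec:background} reviews arithmetic manifolds and states the results that we quote. Section \ref{sec:tilings} describes how hyperplanes meet a tile. In Section \ref{sec:sym}, we choose the labels and control their symmetries. Section \ref{sec:hidden} contains the two constructions and the proof of Theorem \ref{thm:main1}. In Section \ref{sec:comm}, we prove Theorem \ref{thm:main2} and the corollaries.

\section{Background on arithmetic manifolds}
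\label{sec:background}

Let $k\subset\R$ be a totally real number field with ring of integers $\OO$, and let $V$ be a $k$-vector space of dimension $n+1$. A quadratic form $f(x)=\langle x,x\rangle$ on $V$ is \textit{admissible} if it has signature $(n,1)$ and its other Galois conjugates are positive definite. We take $\h^n$ to be one sheet of $\{f=-1\}\subset V\otimes_k\R$. A superscript $+$ on an orthogonal group denotes the subgroup preserving this sheet.

A vector $u$ with $f(u)>0$ determines a hyperplane $H_u=u^\perp\cap\h^n$, whose \textit{negative side} is $\{x:\langle x,u\rangle\le0\}$. Two hyperplanes \textit{cross} if they are distinct and meet in $\h^n$. They are \textit{ultraparallel} if they are a positive distance apart.

Let $L\subset V$ be an $\OO$-lattice on which $\langle\ ,\,\rangle$ takes values in $\OO$. Then $\Lambda=\Or^+(L)$ is a lattice in $\Isom(\h^n)$, and it is cocompact if and only if $f$ is anisotropic. We write $\Lambda(m)$ for the subgroup acting trivially on $L/mL$. For $u\in L$ with $f(u)>0$, the stabilizer of $u$ in $\Lambda(m)$ acts on $H_u$ as a lattice. The following lemma is standard; compare \cite{Mi} and \cite{BT}.

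\begin{lemma}
\label{lem:cong}
Let $S\subset L$ be a finite set of vectors with $f>0$ whose hyperplanes are pairwise ultraparallel, and let $K\subset\h^n$ be compact. For all large $m$:
\begin{itemize}
\item[(a)] $\Lambda(m)$ is torsion-free and preserves orientation;
\item[(b)] distinct vectors of $\Lambda(m)S$ have disjoint hyperplanes;
\item[(c)] if $u\in\Lambda(m)S$ and $H_u$ meets $K$, then $u\in S$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is Minkowski's lemma. For (b), let $w,w'\in S$ and $\gamma\in\Lambda(m)$, and suppose that $H_w$ meets $H_{\gamma w'}$. Then $\langle w,\gamma w'\rangle^2\le f(w)f(w')$. The same inequality holds at the other embeddings of $k$, by Cauchy--Schwarz. So $\langle w,\gamma w'\rangle-\langle w,w'\rangle$ is an element of $m\OO$ with bounded conjugates, and it vanishes if $m$ is large. If $w\ne w'$, this contradicts $\langle w,w'\rangle^2>f(w)f(w')$. If $w=w'$, the two hyperplanes meet at angle zero, and $\gamma w=w$.

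For (c), only finitely many vectors of $L$ have a given value of $f$ and a hyperplane meeting $K$. For large $m$, none of them is congruent to a member of $S$ other than itself.
\end{proof}

A \textit{block} is a connected, complete, finite volume hyperbolic $n$-manifold with non-empty totally geodesic boundary of finite volume. For $n\ge3$, gluing finitely many blocks by isometries that pair off their boundary components gives a complete finite volume manifold \cite{GPS}. The lifts of the blocks form a locally finite tiling of $\h^n$ by convex \textit{tiles}. These are bounded by pairwise disjoint hyperplanes, which we call \textit{walls}. The hyperplanes in Lemma \ref{lem:cong}(b) are the walls of such a tiling. We will use several times that the quotient of a half-space by a discrete group preserving it has infinite volume. In particular, a tile has more than one wall.

The proof of Theorem \ref{thm:main1} uses the following three results. For the first, recall that the bundle of tangent hyperplanes of a hyperbolic manifold is foliated by the lifts of immersed totally geodesic hyperplanes.

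\begin{thm}[\cite{Ra}, \cite{Sh}, \cite{MS}]
\label{thm:ratner}
Let $N$ be a closed hyperbolic manifold of dimension at least $3$. In the bundle of tangent hyperplanes of $N$, a closed proper subset that is a union of leaves is a finite union of compact leaves.
\end{thm}

Indeed, each leaf is compact or dense by Ratner and Shah, and infinitely many compact leaves have dense union by Mozes--Shah.

\begin{thm}[\cite{Wi}, \cite{AGM}]
\label{thm:wise}
Let $\Delta$ be a virtually compact special hyperbolic group, and let $P_1,\dots,P_l$ be a malnormal collection of quasiconvex subgroups. There are finite index subgroups $\dot P_j<P_j$ with the following property. For any finite index normal subgroups $Q_j\lhd P_j$ with $Q_j\subset\dot P_j$, there is a finite index normal subgroup $\Delta'\lhd\Delta$ with $\Delta'\cap P_j=Q_j$ for all $j$.
\end{thm}

This is a form of Wise's Malnormal Special Quotient Theorem. The quotient of $\Delta$ by the normal closure of the $Q_j$ is virtually special, hence residually finite, and the finite groups $P_j/Q_j$ embed in it. Cocompact groups $\Or^+(L)$ are virtually compact special \cite{HW}, \cite{BHW}, and so are their quasiconvex subgroups \cite{Ha}.

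\begin{thm}[Strong approximation; see \cite{PR}]
\label{thm:SA}
Let $L_0$ be an $\OO$-lattice in an admissible quadratic space of dimension at least $3$. For all but finitely many primes $\p$, the image of $\SO^+(L_0)$ in $\Or(L_0/\p L_0)$ contains the kernel of the spinor norm on $\SO(L_0/\p L_0)$. In particular, it is transitive on isotropic lines.
\end{thm}

\section{Tilings of arithmetic manifolds}
\label{sec:tilings}

From here through Section \ref{subsec:QA}, let $f$ be as in Theorem \ref{thm:main1}. After rescaling $f$, we may choose an orthogonal basis $w,e_1,\dots,e_n$ of $V$ with $f(w)=1$, $f(e_1)>0$, and all $f(e_i)\in\OO$. Let $L_0$ be the $\OO$-span of the $e_i$, and let $L=\OO w\oplus L_0$. We regard isometries of $w^\perp$ as isometries of $V$ that fix $w$. Thus the stabilizer of $w$ in $\Lambda(m)$ is $\Lambda_0(m)$, where $\Lambda_0=\Or^+(L_0)$.

Fix $m$ as in Lemma \ref{lem:cong} for $S=\{w\}$. Let $T$ be a tile of the resulting tiling, and let $\Delta_0$ be its stabilizer in $\Lambda(m)$, so that $T/\Delta_0$ is compact. Distinct walls are ultraparallel, and so their stabilizers intersect trivially. Let $\N$ be the set of outward unit normals to the walls of $T$. Since the reflection $\rho$ in $H_w$ lies in $\Lambda$, we have $\N\subset\Lambda w$.

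Let $\E$ be the set of all hyperplanes contained in $T$, including its walls. The hyperplanes that cross no wall of the tiling form a closed, proper, $\Lambda(m)$-invariant set. By Theorem \ref{thm:ratner}, we have the following facts.
\begin{itemize}
\item $\E$ consists of finitely many $\Delta_0$-orbits, and each $E\in\E$ has cocompact stabilizer in $\Delta_0$.
\item There is a positive lower bound on the distance between tangent hyperplanes to distinct members of $\E$.
\end{itemize}
Note that a hyperplane with cocompact stabilizer in a discrete subgroup of $\Or^+(f,k)$ has a normal vector in $V$. This holds because its normal line is the fixed space of a finite index subgroup of the stabilizer.

\begin{lemma}
\label{lem:infinite}
If a hyperplane $Z\notin\E$ meets the interior of $T$, then it crosses infinitely many walls of $T$.
\end{lemma}

\begin{proof}
Suppose not. Then $Z\cap T$ is obtained from $Z$ by removing finitely many half-spaces whose closures at infinity are disjoint. Since $\partial Z$ is connected, $Z\cap T$ contains a half-space $Z^+$ of $Z$.

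Take points of $Z^+$ whose distance from the boundary of $Z^+$ tends to infinity, and translate them into a compact set by $\Delta_0$. Any limit of the corresponding translates of $Z$ lies in $T$. Hence, for large $R$, the tangent hyperplanes of $Z^+$ at distance more than $R$ from its boundary are uniformly close to tangent hyperplanes of members of $\E$. This part of $Z^+$ is connected, so by the second fact above it stays close to a single $E\in\E$. Then $\partial E$ contains an open subset of $\partial Z$, and $Z=E$, a contradiction.
\end{proof}

We need a uniform version of this lemma.

\begin{lemma}
\label{lem:uniform}
For each $r\ge1$, there is a finite family $\mathcal{S}$ of $r$-element subsets of $\N$ with the following property. If a hyperplane crosses some wall of $T$, then for some $S\in\mathcal S$ and $\delta\in\Delta_0$ it crosses $H_\nu$ for every $\nu\in\delta S$.
\end{lemma}

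\begin{proof}
There are finitely many orbits of walls, so we may consider hyperplanes crossing one wall $W$. Choose $\epsilon>0$ smaller than the distance between any two walls. Let $K$ be a compact set of points of $T$ at distance $\epsilon$ from $W$, whose translates by the stabilizer of $W$ cover all such points. Let $\mathcal K$ be the set of hyperplanes that meet $K$ and either cross $W$ or are asymptotic to $W$. This set is compact, and every hyperplane crossing $W$ has a translate in it.

No member of $\mathcal K$ lies in $\E$. Indeed, a hyperplane crossing $W$ leaves $T$, and a hyperplane asymptotic to $W$ has tangent hyperplanes arbitrarily close to those of $W$. By Lemma \ref{lem:infinite}, each member of $\mathcal K$ crosses some $r$ walls of $T$. Crossing a given wall is an open condition, so finitely many $r$-element sets suffice.
\end{proof}

Call $E\in\E$ \textit{isolated} if it crosses no member of $\E$. The walls of $T$ are isolated. The isolated hyperplanes cut $T$ into convex pieces, which we call \textit{rooms}. There are finitely many $\Delta_0$-orbits of rooms, and each room has cocompact stabilizer.

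\begin{lemma}
\label{lem:span}
The normals to the boundary hyperplanes of any room span $V$. So does $\N$.
\end{lemma}

\begin{proof}
A room is not a half-space, so it has distinct boundary hyperplanes $H_u$ and $H_{u'}$. The stabilizer of $u$ in $\Delta_0$ preserves the room, and acts irreducibly on $u^\perp$. Hence $u$ and the orbit of $u'$ span $V$. The same argument applies to $T$.
\end{proof}

\section{Symmetries of labelled tiles}
\label{sec:sym}

Let $\Sigma$ be the group of all isometries of $\h^n$ that preserve $T$. It permutes $\N$, so it preserves the $\OO$-lattice spanned by $\N$. By Lemma \ref{lem:span}, $\Sigma$ is a discrete subgroup of $\Or^+(f,k)$.

Put $r=(n+2)^2$, and fix $\mathcal S$ as in Lemma \ref{lem:uniform}. Also fix $3r$ pairwise disjoint bases of $V$ contained in $\N$. To find them, take one basis, and translate it by suitable powers of a non-trivial element of $\Delta_0$ that fixes a member of $\N$ outside that basis.

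For a prime $\p$ of $k$, write $L_\p=L\otimes\OO_\p$ and $\bar L=L/\p L$. Let $\pi$ be a uniformizer, and let $q$ be the size of the residue field. Lemma \ref{lem:span}, Theorem \ref{thm:SA}, and the finiteness statements in Section \ref{sec:tilings} show that all but finitely many $\p$ satisfy the following conditions.
\begin{itemize}
\item[(P1)] $\p$ is odd and unramified, and $L_\p$ is unimodular and spanned by $\N$. In particular, $\Sigma$ preserves $L_\p$.
\item[(P2)] Each $E\in\E$ has a normal $u_E\in L$ such that $f(u_E)$ is a unit at $\p$. For each room, the vectors $u_E$ of its boundary hyperplanes span $L_\p$.
\item[(P3)] $\SO^+(L_0)$ is transitive on the isotropic lines of $L_0/\p L_0$.
\item[(P4)] The vectors occurring in $\mathcal S$ or in the $3r$ bases remain distinct in $\bar L$, and the bases remain bases.
\end{itemize}

A \textit{labelling} $\xi$ assigns to each vector $\bar\nu\in\bar L$ of norm $1$ an isotropic line $\xi(\bar\nu)\subset\bar\nu^\perp$. For $\nu\in\N$, we write $\xi(\nu)$ for $\xi(\bar\nu)$, and call it the label of the wall $H_\nu$.

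\begin{prop}
\label{prop:labels}
If $q$ is large, there are labellings $\xi_1,\xi_2$ with the following properties.
\begin{itemize}
\item[(a)] If a hyperplane crosses a wall of $T$, then for each $i$, the $\xi_i$-labels of the walls of $T$ that it crosses span $\bar L$.
\item[(b)] If $\sigma\in\Sigma$ satisfies $\xi_j(\sigma\nu)=\sigma\xi_i(\nu)$ for all $\nu\in\N$, then $i=j$ and $\sigma$ acts trivially on $\bar L$.
\end{itemize}
\end{prop}

\begin{proof}
Choose all values of $\xi_1$ and $\xi_2$ independently and uniformly at random. Each $\bar\nu^\perp$ is a non-degenerate quadratic space of dimension $n\ge3$. It has $q^{n-2}+O(q^{n-3})$ isotropic lines, this number is at least $q$, and only $O(q^{n-3})$ of them lie in a given proper subspace. Note also that $|\Or(\bar L)|\le q^{(n+1)^2}$.

For (a), fix $S\in\mathcal S$, $g\in\Or(\bar L)$, and a non-zero $\bar u\in\bar L$. At most two of the $r$ vectors of $g\bar S$ are multiples of $\bar u$. For each of the others, the label lies in $\bar u^\perp$ with probability $O(1/q)$. Summing over $S$, $g$, $\bar u$ and $i$, and using Lemma \ref{lem:uniform}, we see that (a) fails with probability
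\[
O\bigl(q^{(n+1)^2+(n+1)-(r-2)}\bigr)=O(q^{-n}).
\]

For (b), fix $g\in\Or(\bar L)$, and consider the event that $\xi_j(g\bar\nu)=g\xi_i(\bar\nu)$ for all $\nu\in\N$.

\textbf{Case 1: $i\neq j$.} After conditioning on $\xi_i$, any $r$ distinct vectors $\bar\nu$ give independent conditions on $\xi_j$. The event has probability at most $q^{-r}$.

\textbf{Case 2: $i=j$ and $g\ne1$.} Then $g$ moves a vector in each of the $3r$ bases. Among these we can select $r$ vectors for which the pairs $\{\bar\nu,g\bar\nu\}$ are disjoint, since each selection excludes at most two others. These pairs give independent conditions, so again the probability is at most $q^{-r}$.

Summing over $g$, $i$ and $j$, we see that (b) fails with probability $O(q^{(n+1)^2-r})$. Both failure probabilities tend to zero as $q\to\infty$.
\end{proof}

\section{Hidden symmetries}
\label{sec:hidden}

\subsection{Quasi-Arithmetic Manifolds}
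\label{subsec:QA}

Fix $\p$, $\xi_1$ and $\xi_2$ as in Section \ref{sec:sym}. We first describe the gluing maps, then the blocks, and then compute the commensurator.

Since $L_0\otimes\OO_\p$ is unimodular of rank at least $3$, it contains isotropic vectors $x,y$ with $\langle x,y\rangle=1$. Let $\xi_0\subset\bar L$ be the line spanned by $\bar x$. The reflection in $x+\pi y$ sends $x$ to $-\pi y$ and $y$ to $-x/\pi$, and it fixes their orthogonal complement. By weak approximation, there is a vector $z\in V$ orthogonal to $w$, with $f(z)>0$, which is $\p$-adically so close to $x+\pi y$ that the two reflections have the same effect on the lattice $L_\p$. Let $h\in\Or^+(f,k)$ be the reflection in $z$. Then $h$ fixes $w$, and
\begin{equation}
\label{eq:neighbor}
L_\p\cap hL_\p=\{u\in L_\p:\bar u\perp\xi_0\}.
\end{equation}

Let $\Theta$ be the stabilizer of the unordered pair $\{L_0,hL_0\}$ in the group of isometries of $H_w$. It contains $h$, it is commensurable with $\Lambda_0$, and it contains $\Lambda_0(s)$ for some integer $s$. We take $s$ divisible by $m$ and by $\p$, and set $\Delta=\Delta_0\cap\Lambda(s)$. This group acts trivially on $\bar L$, so it preserves both labellings.

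For $i\in\{1,2\}$ and $\nu\in\N$, there is an element $\lambda_{i,\nu}\in\SO^+(L)$ with
\begin{equation}
\label{eq:lambda}
\lambda_{i,\nu}w=\nu,\qquad \lambda_{i,\nu}\xi_0=\xi_i(\nu).
\end{equation}
To see this, start with an element of $\Lambda$ taking $w$ to $\nu$, correct its determinant using the reflection in $e_1$, and apply (P3). We make these choices for representatives of the $\Delta$-orbits in $\N$, and obtain the others by multiplying on the left by elements of $\Delta$. Since $\Lambda(s)$ is normal in $\Lambda$, the stabilizer of $\nu$ in $\Delta$ is $\lambda_{i,\nu}\Lambda_0(s)\lambda_{i,\nu}^{-1}$.

The stabilizers of the orbit representatives form a malnormal collection of quasiconvex subgroups of $\Delta$. Let $\Pi\subset\Lambda_0(s)$ be a sufficiently deep finite index normal subgroup of $\Theta$. Theorem \ref{thm:wise} gives finite index normal subgroups $\Delta_1,\Delta_2\lhd\Delta$ such that the stabilizer of each $\nu\in\N$ in $\Delta_i$ is $\lambda_{i,\nu}\Pi\lambda_{i,\nu}^{-1}$. Let $B_i=T/\Delta_i$. Since $\rho h$ normalizes $\Pi$ and exchanges the sides of $H_w$, the isometry
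\begin{equation}
\label{eq:glue}
\lambda_{1,\nu}\,\rho h\,\lambda_{2,\nu'}^{-1}\in\SO^+(f,k)
\end{equation}
glues the boundary component of $B_2$ represented by $\nu'$ to the boundary component of $B_1$ represented by $\nu$.

Take copies of $B_1$ and copies of $B_2$ with the same total number of boundary components. Match the two sets of components in any way, and glue by the maps (\ref{eq:glue}). A component of the result is a closed manifold $\h^n/\Gamma$, which we develop so that $T$ is a tile.

Each tile has a \textit{type} $i\in\{1,2\}$, and adjacent tiles have different types. A tile of type $i$ has the form $aT$, for a \textit{chart} $a\in\SO^+(f,k)$ that is well defined up to right multiplication by $\Delta_i$. In particular, $\Gamma\subset\SO^+(f,k)$. We attach to the tile $aT$ the unimodular lattice $aL_\p$. Since $\rho h$ is an involution, the gluing is symmetric in the two types, and (\ref{eq:neighbor}) and (\ref{eq:lambda}) give the following rule. If $aT$ has type $i$, and $a'T$ is the tile across the wall $aH_\nu$, then
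\begin{equation}
\label{eq:rule}
aL_\p\cap a'L_\p=a\{u\in L_\p:\bar u\perp\xi_i(\nu)\}.
\end{equation}

\begin{lemma}
\label{lem:max}
Every hyperplane with cocompact stabilizer in $\Gamma$ is contained in a tile.
\end{lemma}

\begin{proof}
Suppose that $H_u$ has cocompact stabilizer and is contained in no tile. We may take $u\in V$. Define the \textit{height} of a tile $aT$ to be the least integer $j$ such that $\pi^ju\in aL_\p$. The stabilizer of $H_u$ sends $u$ to $\pm u$, so it preserves heights. It has finitely many orbits of tiles whose interiors meet $H_u$. Hence one of these tiles, say $aT$ of type $i$, has maximal height $j$.

The vector $u'=a^{-1}\pi^ju$ lies in $L_\p$ and is non-zero in $\bar L$. Since $H_u$ is not contained in $aT$, it crosses a wall of $aT$. By Proposition \ref{prop:labels}(a), it crosses a wall $aH_\nu$ such that $\xi_i(\nu)$ is not orthogonal to $\bar u'$. Let $a'T$ be the tile across this wall. Its interior meets $H_u$, and $\pi^ju\notin a'L_\p$ by (\ref{eq:rule}). So $a'T$ has height greater than $j$, a contradiction.
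\end{proof}

Let $\mathcal H$ be the set of hyperplanes with cocompact stabilizer in $\Gamma$. This set is unchanged on passing to a finite index subgroup, so it is invariant under $C(\Gamma)$. For two of its members, consider the number
\[
\kappa(H_u,H_{u'})=\frac{\langle u,u'\rangle^2}{f(u)f(u')}\in k,
\]
which is invariant under all isometries of $\h^n$.

\begin{lemma}
\label{lem:canonical}
The commensurator $C(\Gamma)$ preserves the tiling.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:max}, $\mathcal H$ is the union of the sets $a\E$ over all charts $a$. The members of $\mathcal H$ that cross no other member are therefore the images of the isolated hyperplanes. So $C(\Gamma)$ preserves the decomposition of $\h^n$ into rooms. It remains to recognize the walls among the hyperplanes separating two rooms.

Let $R$ and $R'$ be adjacent rooms, and consider $\kappa(E,E')$ for boundary hyperplanes $E$ of $R$ and $E'$ of $R'$. If the rooms lie in one tile, all these numbers are integral at $\p$, by (P2). Suppose instead that they lie in adjacent tiles $aT$ and $a'T$. The lattices $aL_\p$ and $a'L_\p$ are unimodular and, by (\ref{eq:rule}), distinct. So the pairing between them is not integral. By (P2), some $\kappa(E,E')$ is not integral at $\p$. This distinction is preserved by $C(\Gamma)$.
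\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Let $g\in C(\Gamma)$. By Lemma \ref{lem:canonical}, $g$ takes each tile $aT$, of some type $i$, to a tile $bT$, of some type $j$. Then $\sigma=b^{-1}ga$ lies in $\Sigma$. Hence $g\in\Or^+(f,k)$, and $g(aL_\p)=bL_\p$ by (P1). This holds for all tiles, and by (\ref{eq:rule}) the label of a wall is determined by the lattices on its two sides. It follows that $\xi_j(\sigma\nu)=\sigma\xi_i(\nu)$ for all $\nu\in\N$. By Proposition \ref{prop:labels}(b), $i=j$ and $\sigma\equiv1\pmod\p$. In particular $\det\sigma=1$, and so $C(\Gamma)\subset\SO^+(f,k)$.

Suppose that $g$ has finite order. Then it fixes a point, so it either preserves a tile or exchanges two adjacent tiles. The latter is impossible, because $g$ preserves types. Thus $g$ is conjugate to a finite order element $\sigma\equiv1\pmod\p$. Since $\p$ is odd and unramified, $g=1$.

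The stabilizer of $T$ in $C(\Gamma)$ lies in the discrete group $\Sigma$, so $C(\Gamma)$ is discrete. Therefore $\Gamma'=C(\Gamma)$ is a torsion-free cocompact lattice in $\SO^+(f,k)$. It contains $\Gamma$ with finite index, so $C(\Gamma')=C(\Gamma)=\Gamma'$.

Finally, consider the set of primes at which some value of $\kappa$ on $\mathcal H\times\mathcal H$ is not integral. It is a commensurability invariant. It is finite, because $\Gamma$ is finitely generated and $\mathcal H/\Gamma$ is finite. By the proof of Lemma \ref{lem:canonical}, it contains $\p$. Varying $\p$ therefore gives infinitely many commensurability classes.
\end{proof}

\subsection{Hybrid Manifolds}
\label{subsec:hybrid}

We now turn to the manifolds of Theorem \ref{thm:main2}. This subsection is independent of Sections \ref{sec:tilings}, \ref{sec:sym} and \ref{subsec:QA}, and we assume that $n\ge4$.

Fix $k$. We say that a block has \textit{color} $f$ if its holonomy group is conjugate into $\Or^+(f,k)$. Two colors are regarded as equal if the forms are similar over $k$. A gluing of colored blocks is \textit{proper} if adjacent blocks have different colors. The next proposition is a version of the arguments in \cite{GPS}, \cite{Rai} and \cite{GL}. We include a proof that covers closed and cusped manifolds together.

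\begin{prop}
\label{prop:colors}
Let $\h^n/\Gamma$ and $\h^n/\Gamma'$ be proper gluings of colored blocks, and suppose that $\Gamma''=\Gamma\cap\Gamma'$ is a lattice. Then the two colored tilings of $\h^n$ coincide.
\end{prop}

\begin{proof}
Let $T$ and $T'$ be tiles of the two tilings whose interiors meet. It suffices to show that they have the same color, since then no wall of either tiling can meet the interior of a tile of the other. Let $P=T\cap T'$, and let $\Delta$ be its stabilizer in $\Gamma''$. Then $P/\Delta$ has finite volume, so $P$ has at least two facets.

We claim that the limit set of $\Delta$ lies in no proper round subsphere. Let $F$ be a facet of $P$, contained in a wall $W$ of $T$, say. Then $F=W\cap T'$. If $F=W$, the limit set contains $\partial W$. Otherwise, $F$ has finite volume modulo its stabilizer, so it is bounded by at least two $(n-2)$-planes $W\cap W'$, where $W'$ is a wall of $T'$.

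Each such plane projects to a properly immersed submanifold of $\h^n/\Gamma''$. Deep in a cusp, $W$ and $W'$ are vertical over affine hyperplanes that are rational for the translation lattice. The same is true of their intersection, so the submanifold has finite volume. A finite index subgroup of the stabilizer of the plane preserves $P$. As $n-2\ge2$, the limit set of $\Delta$ therefore contains the boundary sphere of the plane. In either case, any round sphere containing the limit set contains $\partial W$. Applying this to two facets proves the claim.

It follows that a linear map of $\R^{n+1}$ commuting with $\Delta$ is a scalar. Indeed, it preserves the attracting eigenline of a loxodromic element. The corresponding eigenspace is $\Delta$-invariant, so it contains the lines of the whole limit set, and these span.

Now $\Delta$ preserves two $k$-structures $V,V'\subset\R^{n+1}$, on which the Lorentz form restricts to the colors of $T$ and $T'$. We have $\mathrm{Hom}_\Delta(V,V')\otimes_k\R=\mathrm{End}_\Delta(\R^{n+1})=\R$. So $V'=\mu V$ for some real number $\mu$, and the two forms are similar.
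\end{proof}

For closed examples, let $k=\Q(\sqrt2)$ and $t=1+\sqrt2$. For cusped examples, let $k=\Q$ and $t=2$. Let $L$ be the free $\OO$-module with basis $w_0,\dots,w_n$ and form $f$ given by
\[
\langle w_i,w_i\rangle=1,\qquad \langle w_i,w_j\rangle=-t\quad(i\ne j).
\]
The Gram matrix has eigenvalue $1+t$ with multiplicity $n$, and simple eigenvalue $1-nt$. So $f$ is admissible. When $k=\Q$ it is isotropic, since it has at least five variables. The hyperplanes $H_{w_i}$ are pairwise ultraparallel. We choose the sheet $\h^n$ to contain a positive multiple $o$ of $\sum w_i$. This point lies strictly on the negative side of every $H_{w_i}$.

Since $f(w_0)=1$, we have an orthogonal splitting $L=\OO w_0\oplus L_0$. For totally positive $b\in\OO$, let $L_b=\langle b\rangle\oplus L_0$, and let $f_b$ be its form. Thus $f_1=f$.

\begin{lemma}
\label{lem:forms}
The forms $f_b$ lie in infinitely many similarity classes.
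\end{lemma}

\begin{proof}
This is the usual local argument; compare \cite{GL}. Given finitely many values of $b$, choose an odd prime $\p$ at which all their lattices are unimodular, and choose $b'$ of valuation one at $\p$.

\textbf{Case 1: $n$ is odd.} The determinant modulo squares is a similarity invariant, and it distinguishes $f_{b'}$ from the given forms.

\textbf{Case 2: $n$ is even.} Modulo squares, $d=(-1)^{n/2}\det L_0$ equals $(-1)^{n/2}(1-nt)$. This is not a square in $k$. Over $\Q(\sqrt2)$ its two conjugates have opposite signs, and over $\Q$ it is negative or congruent to $3$ modulo $4$. So we may choose $\p$ such that $d$ is a non-residue. Over $k_\p$, the form $f_{b'}$ then has Witt index $n/2-1$, while the given forms have Witt index $n/2$.
\end{proof}

Choose $n+3$ values of $b$ whose colors differ from each other and from $f$. Take $m$ so large that Lemma \ref{lem:cong} applies to each of these $L_b$, with $S$ consisting of the generator of $\langle b\rangle$. We also require that it applies to $L$, with $S=\{w_0,\dots,w_n\}$ and $K$ a ball about $o$ meeting every $H_{w_i}$. Let $Y$ be the quotient of $H_{w_0}$ by the level $m$ congruence subgroup of $\Or^+(L_0)$, and fix an orientation of $Y$.

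\begin{lemma}
\label{lem:blocks}
For each chosen $b$, there are oriented blocks of color $f_b$ with boundary $Y\sqcup -Y$, and with boundary $Y\sqcup Y\sqcup-Y\sqcup-Y$.
\end{lemma}

\begin{proof}
Let $w$ generate $\langle b\rangle$. In the tiling given by Lemma \ref{lem:cong}, let $U$ be the tile adjacent to $H_w$ on its negative side. Translating $H_w$ by powers of a suitable loxodromic element that preserves another wall of $U$, we obtain walls arbitrarily far from $H_w$. So $\langle w,\nu\rangle$ takes infinitely many values on the outward normals $\nu\in L_b$ of norm $b$.

Consider the elements of the level $m$ congruence subgroup that preserve $U$ and fix $w$ modulo $m'$. They preserve the residue of $\langle w,\nu\rangle$ modulo $m'$, and they include the stabilizer of $w$. So for large $m'$, the quotient of $U$ by this group is a block with one boundary component $Y$ and at least two others. Doubling along all the others gives the first block. For the second, double along one of them, and then double along everything except the two resulting copies of $Y$. The reflections in the walls are defined over $k$, so doubling preserves the color.
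\end{proof}

Use the $n+3$ colors to make blocks $D_0,\dots,D_n$ and $D_*$, each with two boundary components, and a block $X$ with four. A \textit{network} is a connected oriented proper gluing of copies of $D_*$ and $X$, with two boundary components $Y$ and $-Y$ left unglued, both on copies of $D_*$. For example, $D_*$ is a network.

The manifold $N=\h^n/\Lambda(m)$, where $\Lambda=\Or^+(L)$, contains disjoint two-sided hypersurfaces $Y_0,\dots,Y_n$, which are the images of the $H_{w_i}$. Each is isometric to $Y$, since permutations of the $w_i$ lie in $\Lambda$. Cut $N$ along all of them. For each $i$, attach $D_i$ to the negative side of $Y_i$, and join the other boundary component of $D_i$ to the positive side of $Y_i$ by a network. We make all gluings compatible with orientations. The result is a connected orientable manifold $M=\h^n/\Gamma$, and the gluing is proper. It is closed if $k=\Q(\sqrt2)$, and cusped if $k=\Q$.

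\begin{thm}
\label{thm:hybrid}
For any choice of networks, $C(\Gamma)=\Gamma$.
\end{thm}

\begin{proof}
Let $T$ be the tile containing $o$ in the tiling that comes from $N$. By Lemma \ref{lem:cong}(c), each $H_{w_i}$ is a wall of $T$, with outward normal $w_i$. Let $p_M$ and $p_N$ be the covering projections from $\h^n$. We identify $N\setminus\bigcup Y_i$ with a subset of $M$, and arrange that $p_M=p_N$ on the interior of $T$.

Let $g\in C(\Gamma)$. By Proposition \ref{prop:colors}, $g$ preserves the colored tiling that comes from $M$. So $gT$ is a tile of color $f$, and there is an isometry $a$ with $p_M=p_N\circ a$ on its interior. Put $\sigma=ag$.

The tile across the wall $gH_{w_i}$ of $gT$ has the color of $D_i$. In $M$, this color meets the color $f$ only along the negative side of $Y_i$. Hence $\sigma w_i\in\Lambda(m)w_i$, and so $\sigma w_i\equiv w_i\pmod{mL}$ for every $i$. The $w_i$ form a basis of $L$, so $\sigma\in\Lambda(m)$. On the interior of $T$ we now have
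\[
p_M\circ g=p_N\circ\sigma=p_N=p_M.
\]
Therefore $g\in\Gamma$.
\end{proof}

\section{Commensurability classes}
\label{sec:comm}

If $C(\Gamma)=\Gamma$, then $\Gamma$ contains every lattice that shares a finite index subgroup with it. So two manifolds with this property are commensurable only if they are isometric. To count them, we glue blocks according to graphs, as in \cite{GL}.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
For a permutation $\tau$ of $\mathbb Z/l$, let $\mathcal G_\tau$ be the directed graph with edges $j\to j+1$ and $j\to\tau(j)$. Glue a copy of $X$ for each vertex to a copy of $D_*$ for each edge, using the directions to match orientations. For the edge $0\to1$ of the cycle, use instead two copies of $D_*$, one at each endpoint, and leave their other ends free. This is a network. Let $M_\tau$ be the manifold of Theorem \ref{thm:hybrid} built with this network at $Y_0$, and with $D_*$ at the other $Y_i$. Its volume is at most a constant times $l$.

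By Proposition \ref{prop:colors}, an isometry $M_\tau\to M_{\tau'}$ preserves blocks and colors. So it induces an isomorphism between $\mathcal G_\tau$ and $\mathcal G_{\tau'}$ as undirected graphs. A given $4$-valent graph arises from at most $l\cdot8^l$ permutations. Indeed, there are at most $l\cdot4^l$ ways to trace out the cycle, and at most $2^l$ ways to choose the remaining outgoing edges. We therefore obtain at least $l!/(l\cdot8^l)$ pairwise non-isometric manifolds, and they are pairwise incommensurable. Taking $l$ proportional to $v$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main1}]
An orbifold commensurable with $M$ can be written as $\h^n/\Gamma'$, where $\Gamma'$ shares a finite index subgroup with $\Gamma$. Then $\Gamma'\subset N(\Gamma')\subset C(\Gamma')=\Gamma$. The first assertion follows, since $\Gamma$ is torsion-free and preserves orientation. The second follows because a self-map of non-zero degree of a closed hyperbolic manifold of dimension at least $3$ is homotopic to an isometry \cite[Chapter 6]{Th}.
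\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main2}]
The group $\Gamma=\pi_1(M_\tau)$ surjects onto the fundamental group of the graph dual to its blocks, which is free of rank at least $l$. For large $l$, it therefore surjects onto $G$. The kernel $\Gamma'$ satisfies $\Gamma\subset N(\Gamma')\subset C(\Gamma')=\Gamma$. So $\h^n/\Gamma'$ has isometry group $G$ and no hidden symmetries.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main3}]
Let $\Gamma<\Isom(\h^n)$ be a non-uniform lattice, with $n\ge3$. Schwartz \cite{Sch} proved that its quasi-isometry group is $C(\Gamma)$. He also proved that any finitely generated group quasi-isometric to $\Gamma$ maps with finite kernel onto a lattice commensurable with $\Gamma$. Applying these results to a cusped example from Theorem \ref{thm:main2} gives the corollary.
\end{proof}

\end{document}
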